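\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\def\cx{\mathbb C}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\m{\mathfrak m}
\def\Sym{\mathrm{Sym}}

\begin{document}

\title{Counting varieties of general type with stabilizing divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of canonically polarized manifolds of dimension $n\ge2$ and volume at most $v$ has between $v^{c_1v}$ and $v^{c_2v}$ components, connected or irreducible. The same holds for the moduli space of surfaces of general type, where Catanese's upper bound for regular surfaces was $v^{77v^2}$. The upper bound is obtained by introducing stabilizing divisors, compactifying with twisted covers, and applying a B\'ezout inequality on a space whose dimension is linear in $v$.
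\end{abstract}

\maketitle

\section{Introduction}

One of the first invariants of a moduli space is its number of components. For curves of a given genus this number is one. For surfaces of general type with $K^2=v$ it is finite, and its rate of growth has been an open problem since the early 1990s. Catanese \cite{Ca} proved that at most $v^{77v^2}$ irreducible components contain regular surfaces, and gave a weaker bound for arbitrary surfaces. These are the best upper bounds that we know of. In the other direction, Manetti \cite{Ma} found $v^{(\log v)/5}$ connected components of simply connected surfaces, for infinitely many $v$. L\"onne and Penegini \cite{LP} obtained further lower bounds, and noted that Catanese's bound is not known to be sharp. The parallel problem for real hyperbolic manifolds of dimension at least four was solved by Burger, Gelander, Lubotzky and Mozes \cite{BGLM}: the number of volume at most $v$ lies between $v^{c_1v}$ and $v^{c_2v}$.

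This article shows that the same law holds for canonically polarized manifolds of every dimension $n\ge 2$. The method has a parallel in Gromov--Witten theory. Ionel and Parker \cite{IP}, following Cieliebak and Mohnke \cite{CM}, control moduli spaces of maps by rigidifying their elements. They intersect with a sufficiently positive divisor to get a stable marked curve, decorate that curve with a twisted $G$-cover, work over the resulting cover of Deligne--Mumford space, and finally divide by the number of decorations. We adapt the first of these steps to varieties instead of maps. Our construction replaces the Hilbert scheme by a parameter space whose dimension is linear in $v$, and on such a space B\'ezout's theorem gives the right order of growth. (Marking by divisors has also been used for estimates, on Gromov--Witten invariants, by McLean \cite{Mc}.)

\medskip

We work over $\cx$. For $n\ge3$, let $\M_n(v)$ be the moduli space of smooth projective $n$-folds with $K_X$ ample and $K_X^n\le v$ \cite{Vi}. For $n=2$ we also allow Du Val singularities, so that $\M_2(v)$ is Gieseker's moduli space of canonical models of surfaces of general type \cite{Gi}. Write $\gamma_n(v)$ and $\iota_n(v)$ for the numbers of connected and of irreducible components of $\M_n(v)$. Our main result determines the order of growth of their logarithms.

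\begin{theorem}\label{main}
For each $n\ge2$ there are constants $0<c_1<c_2$ such that, for all large $v$,
$$
v^{c_1v}\ \le\ \gamma_n(v)\ \le\ \iota_n(v)\ \le\ v^{c_2v}.
$$
\end{theorem}

The upper bound is a consequence of a statement about a wider class of varieties.

\begin{defn}\label{size}
A normal projective $n$-fold $X$ with Gorenstein canonical singularities has {\em size at most $v$} if it carries an ample line bundle $L_0$ such that $L_0-K_X$ is nef and $L_0^n\le v$.
\end{defn}

\begin{ex}
Each point of $\M_n(v)$ has size at most $v$, with $L_0=K_X$. If $X$ is smooth and $K_X$ is numerically trivial, any ample $L_0$ can be used.
\end{ex}

\begin{theorem}\label{families}
For each $n\ge2$ there is a constant $c$ with the following property. For every $v\ge2$ there are at most $v^{cv}$ flat projective families, each over an irreducible variety of dimension at most $cv$, such that every $n$-fold of size at most $v$ is a fiber of one of them.
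\end{theorem}

\begin{cor}
Fix $n\ge2$ and let $v$ be large.
\begin{enumerate}[(a)]
\item Consider the compact complex $n$-manifolds that admit a K\"ahler--Einstein metric with $\mathrm{Ric}=-\omega$ and volume at most $v$. The logarithms of the numbers of their fundamental groups, diffeomorphism types and deformation types all lie between two positive multiples of $v\log v$.
\item The smooth $n$-folds with $K_X\equiv0$ that have an ample line bundle of degree at most $v$ form at most $v^{cv}$ deformation types.
\end{enumerate}
\end{cor}

\begin{proof}
By the Aubin--Yau theorem, the manifolds in (a) are those with $K_X$ ample and $(2\pi)^nK_X^n/n!\le v$. In a flat projective family over an irreducible variety, the smooth fibers lie over a connected open set, so they are deformation equivalent and diffeomorphic. Thus the upper bounds follow from Theorem~\ref{families}. The lower bound is Proposition~\ref{lower}.
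\end{proof}

The examples that give the lower bound are irregular. For regular surfaces, Theorem~\ref{main} shows that Catanese's bound is far from sharp, but we do not determine the exact rate of growth within that subclass.

\medskip

The proof of Theorem~\ref{families} has three steps. (i) Stabilizing divisors cut out a curve $C\subset X$ and present it as a simply branched cover of $\P^1$. We record this cover together with a jet, of order depending only on $n$, of each branch point as $C$ moves in $X$. This is a list of $O(v)$ numbers. (ii) These data determine $X$, and the data that occur lie in determinantal loci on which the varieties fit into flat families. (iii) On the compactification by twisted covers, the determinantal equations have degree polynomial in $v$, so the number of components is $v^{O(v)}$.

The principle that a variety is determined by a neighborhood of a positively embedded subvariety is classical (see \cite{Gr}). The B\'ezout inequality is the one of Ein and Lazarsfeld \cite{EL}. The lower bound, in Section~\ref{s7}, adapts the subgroup count of \cite{BGLM} to a ball quotient; the main contribution of this article is the upper bound. No theorem of \cite{IP} is assumed.

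\section{Families of covers}\label{s2}

This section sets up the space of decorated curves over which everything else takes place. The facts needed later are a nef vector bundle on a compactification of this space, and an estimate for its sections.

Fix integers $N\ge3$ and $b\ge4$. Let $U$ be the set of $b$-tuples $\beta=(\beta_1,\dots,\beta_b)$ of distinct complex numbers with $\beta_1=0$ and $\beta_2=1$. Adding $\infty$ as a last marked point identifies $U$ with $\M_{0,b+1}$. We also regard $U$ as an open subset of $\P^{b-2}$, using the homogeneous coordinates $[\beta_2:\dots:\beta_b]$. Set
$$
\|\beta\|=\max_i|\beta_i|\ge1,\qquad \Pi(x)=\prod_i(x-\beta_i),\qquad \Delta=\prod_{i<j}(\beta_i-\beta_j).
$$

Let $H$ be the Hurwitz space of degree $N$ maps $x:C\to\P^1$, with $C$ smooth and connected, that have one simple ramification point $q_i$ over each $\beta_i$ and no other ramification. We assume that $H$ is not empty, and write $P=x^{-1}(\infty)$. Such a cover has monodromy group $S_N$, so it has no automorphisms, and it is determined by $\beta$ and $b$ transpositions. Hence $H$ is a smooth variety, finite and \'etale over $U$, with
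\begin{equation}\label{degH}
\deg(H/U)\le N^{2b}.
\end{equation}

A {\em decoration} of a cover is an ordering of the points over $\infty$ and over each $\beta_i$, together with a choice of one of the two local coordinates $w_i$ at $q_i$ that satisfy
$$
w_i^2=x-\beta_i .
$$
Decorated covers form a finite \'etale cover $H'\to H$ of constant degree $d'$. This degree is much larger than the bound we are aiming for, but it will cancel.

By \cite{ACV}, $H$ is an open substack of the proper Deligne--Mumford stack $\mathcal B$ of twisted $S_N$-covers of stable rational curves with $b+1$ marked points. Let $Y$ be the normalization in $H'$ of the closure of $H$ in $\mathcal B\times\P^{b-2}$. It has the following properties.

\begin{enumerate}[(a)]
\item $Y$ is a normal proper Deligne--Mumford stack with projective coarse space, and $H'$ is a dense open subset. The pullback $B$ of $\O(1)$ from $\P^{b-2}$ is nef.
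\item The universal cover extends to a family of admissible covers $\phi:\mathcal C\to\mathcal P$ over $Y$ (\cite{ACV}, \cite{HM}). Here $\mathcal P$ is a family of stable rational curves and $\phi$ is finite. If $\Omega$ is the relative dualizing sheaf of $\mathcal P$ twisted by its marked points, and $\Sigma$ is the reduced preimage of the marked points, then $\phi^*\Omega=\omega_{\mathcal C/Y}(\Sigma)$. In particular, $\pi:(\mathcal C,\Sigma)\to Y$ is a family of stable pointed curves.
\item For $m\ge3$, the vector bundle
$$
\E=\pi_*\big(\omega_{\mathcal C/Y}(\Sigma)^{\otimes m}\big)
$$
commutes with base change and is nef. This is Koll\'ar's semipositivity theorem, which holds for every family of stable pointed curves (\cite[\S4]{K1}; see also \cite{Fj}).
\end{enumerate}

On a smooth fiber of $\mathcal P$, the form $dx/\Pi(x)$ generates $\Omega$ over $\cx$ and vanishes to order $b-1$ at $\infty$. Writing sections as $F\cdot(dx/\Pi)^m$ therefore identifies the fiber of $\E$ at a point of $H'$ with
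\begin{equation}\label{fiberE}
H^0(C,\O(aP)),\qquad a=m(b-1).
\end{equation}

\begin{lemma}\label{growth}
Let $\eta$ be a section of $\E$ on a chart around a point $y_0\in Y$, and let $F$ be the corresponding function on the fibers over $H'$. After shrinking the chart, there is a constant $c$ with
$$
|F|\le c\,(\|\beta\|+|x|)^a .
$$
\end{lemma}

\begin{proof}
Choose $l\ge2$ so that the functions $\beta_i'=\beta_i/\beta_l$ are all regular at $y_0$. The coordinate $x'=x/\beta_l$ sends the first, the $l$-th and the last marked point to $0$, $1$ and $\infty$. It therefore extends to the morphism $\mathcal P\to\P^1$ obtained by forgetting the other marked points, which contracts all but one component of each fiber. By stability, each contracted tree contains at least two marked points, so it is mapped to some $\beta'_i$. Thus $x'$ is a coordinate on $\mathcal P$ away from the loci $x'=\beta_i'$ and $x'=\infty$. In that region $\Omega$ is generated by $dx'/\Pi'$, where $\Pi'=\prod(x'-\beta_i')$.

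Write $\eta=F'\cdot(dx'/\Pi')^m$, so that $F=\beta_l^aF'$. Fix $Na+1$ distinct complex numbers, all different from the values $\beta_i'(y_0)$. Since $\phi$ is finite and $\eta$ is a regular section of $\phi^*\Omega^m$, the function $F'$ is bounded, uniformly near $y_0$, at the points where $x'$ takes one of these values. On each fiber over $H'$, the $p$-th elementary symmetric function of the $N$ branches of $F'$ is a polynomial in $x'$ of degree at most $pa$. By Lagrange interpolation its coefficients are bounded near $y_0$. Consequently $|F'|\le c\,(1+|x'|)^a$, and the lemma follows because $|\beta_l|\le\|\beta\|$.
\end{proof}

\section{Stabilizing divisors}\label{s3}

We next define the divisors that turn a variety into a point of $H$, and show that they exist with degree bounded in terms of the size. From now on $n\ge2$ is fixed, and
$$
k=n+4 .
$$

\begin{defn}\label{positive}
A line bundle $L$ on a normal projective $n$-fold $X$ is {\em sufficiently positive} if
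\begin{enumerate}[(i)]
\item $L$ is very ample and the ring $\bigoplus_j H^0(X,L^j)$ is generated in degree one;
\item $H^i(X,L^j)=0$ when $i>0$ and $j>0$, and when $i<n$ and $j<0$;
\item $N=L^n$ satisfies $N\ge3$ and $K_X\cdot L^{n-1}\le N$.
\end{enumerate}
Sections $s_0,\dots,s_n$ of such a bundle, with divisors $D_0,\dots,D_n$, form a {\em stabilizing system} if
\begin{enumerate}[(i)]
\setcounter{enumi}{3}
\item $D_2,\dots,D_n$ meet transversally in a connected curve $C$ in the smooth locus of $X$;
\item $s_0$ and $s_1$ have no common zero on $C$, and $x=s_1/s_0:C\to\P^1$, with a chosen ordering of its branch points, is a point of $H$.
\end{enumerate}
\end{defn}

In this situation $P=C\cap D_0$. The adjunction and Riemann--Hurwitz formulas show that the number of branch points satisfies
\begin{equation}\label{bbound}
4\ \le\ b\ =\ (K_X+(n-1)L)\cdot L^{n-1}+2N\ \le\ (n+2)N .
\end{equation}

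\begin{lemma}\label{exist}
There is a constant $\mu=\mu(n)$ such that every $n$-fold of size at most $v$ has a stabilizing system with $N\le\mu^nv$.
\end{lemma}

\begin{proof}
Take $L_0$ as in Definition~\ref{size}. Then $jL_0-K_X$ is ample for $j\ge2$. Canonical singularities are klt and Cohen--Macaulay, so Kawamata--Viehweg vanishing and Serre duality show that $H^i(X,L_0^j)=0$ for $i>0$, $j\ge2$, and for $i<n$, $j<0$.

Koll\'ar's effective base point freeness theorem \cite[Theorem 1.1]{K2} says that if $L_0$ is a nef line bundle on a projective klt $n$-fold and $2L_0-K_X$ is nef and big, then $L_1=L_0^{\mu_1}$ is globally generated for an explicit $\mu_1=\mu_1(n)$. Put $L=L_1^{n+2}$ and $\mu=(n+2)\mu_1$. For $j\ge1$ the bundle $L^j$ is $0$-regular with respect to $L_1$. By Mumford's theorem \cite[Theorem 1.8.5]{La}, the map $H^0(L^j)\otimes H^0(L)\to H^0(L^{j+1})$ is then surjective. Since $L$ is ample, this gives (i). Condition (ii) was shown above, and (iii) holds because $\mu\ge 4$ and $L-K_X$ is nef.

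The singular set of $X$ has codimension at least two, so general $s_2,\dots,s_n$ satisfy (iv) by Bertini's theorem. General $s_0,s_1$ cut out a Lefschetz pencil on $C$ whose member $s_0=0$ is reduced. Replacing $s_1$ by a combination of $s_1$ and $s_0$ moves the first two branch points to $0$ and $1$, which gives (v).
\end{proof}

The curve $C$ does not determine $X$, but a thickening of bounded order does. Let $C_k\subset X$ be the subscheme defined by $s_2^k=\dots=s_n^k=0$.

\begin{prop}\label{restrict}
Let $(X,L)$ have a stabilizing system.
\begin{enumerate}[(a)]
\item For $0\le j<k$, restriction is an isomorphism $H^0(X,L^j)\cong H^0(C_k,L^j)$.
\item The homogeneous ideal $I$ of $X$ in $S=\Sym\,H^0(X,L)$ is generated in degrees less than $k$, and so are the relations among its minimal generators.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The sections $s_2^k,\dots,s_n^k$ form a regular sequence along $C$, so their Koszul complex resolves $L^j|_{C_k}$. For $1\le i\le n-1$, its $i$-th term is a sum of copies of $L^{j-ik}$. These are negative powers of $L$, so by (ii) they have no cohomology in degrees less than $n$. The statement follows.

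(b) By (i), $S/I=\bigoplus_jH^0(X,L^j)$. The local cohomology of this module at the irrelevant ideal vanishes in cohomological degrees $0$ and $1$, and equals $\bigoplus_jH^i(X,L^j)$ in degree $i+1\ge2$. By (ii), its Castelnuovo--Mumford regularity is at most $n+1$. Therefore $\mathrm{Tor}^S_p(S/I,\cx)$ lies in degrees at most $n+1+p$ \cite[Chapter 4]{Ei}. Take $p=1$ and $p=2$.
\end{proof}

\section{The stabilization procedure}\label{s4}

In this section we describe the sections of $L^j$ on $C_k$ in terms of the cover $x:C\to\P^1$ and the motion of its branch points. The description makes sense for arbitrary values of these data, whether or not they come from a variety.

Let
$$
A=\cx[y_2,\dots,y_n]/(y_2^k,\dots,y_n^k),\qquad \kappa=(n-1)(k-1),
$$
and let $\m$ be the maximal ideal of $A$. The nonzero monomials $y^\alpha$ form a basis of $A$ and have degree $|\alpha|\le\kappa$. For $\delta\in\m$, define
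\begin{equation}\label{Odelta}
u=w\,(1-\delta w^{-2})^{1/2},\qquad \O_\delta=A[[w^2]]\oplus u\,A[[w^2]]\ \subset\ A((w)).
\end{equation}
The binomial series in \eqref{Odelta} is a finite sum because $\delta^{\kappa+1}=0$. Since $u^2=w^2-\delta$, the set $\O_\delta$ is the subring $A[[u]]$. It is contained in $w^{-2\kappa}A[[w]]$ and is unchanged when $w$ is replaced by $-w$. An element $g=g_0+wg_1$, with $g_0,g_1\in A((w^2))$, lies in $\O_\delta$ if and only if
\begin{equation}\label{member}
g_0\in A[[w^2]]\qquad\text{and}\qquad(1-\delta w^{-2})^{-1/2}g_1\in A[[w^2]] .
\end{equation}

Our parameter space is
$$
T=H\times\m^{\oplus b},
$$
whose points we write as $t=(C,x,\delta_1,\dots,\delta_b)$. The second factor is a vector space of dimension $J=b\,(k^{n-1}-1)$.

\begin{defn}\label{Rj}
For $t\in T$ and $j\ge1$, let $R_j(t)$ be the space of sums $f=\sum_\alpha f_\alpha y^\alpha$, where the $f_\alpha$ are rational functions on $C$, such that
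\begin{enumerate}[(i)]
\item each $f_\alpha$ is regular away from $P$ and the points $q_i$;
\item $x^{|\alpha|-j}f_\alpha$ is regular at the points of $P$;
\item for each $i$, the expansion of $f$ in the coordinate $w_i$ lies in $\O_{\delta_i}$.
\end{enumerate}
\end{defn}

This definition does not depend on the signs of the $w_i$. Multiplication of $A$-valued functions gives maps $R_j(t)\otimes R_{j'}(t)\to R_{j+j'}(t)$.

\begin{prop}\label{model}
A stabilizing system on $(X,L)$ determines a point $t\in T$ and isomorphisms
$$
H^0(X,L^j)\cong R_j(t),\qquad 1\le j<k,
$$
that are compatible with multiplication.
\end{prop}

\begin{proof}
The sections $s_0,\dots,s_n$ have no common zero, so they define a morphism $\Phi:X\to\P^n$. Let $z_0,\dots,z_n$ be the coordinates on $\P^n$, and put $x=z_1/z_0$ and $y_i=z_i/z_0$. Then $C_k$ is the preimage of the thickened line $\Lambda=\{z_2^k=\dots=z_n^k=0\}$. Projection to $[z_0:z_1]$ retracts $\Lambda$ onto $\P^1$, and the direct image of $\O_\Lambda(j)$ is $\bigoplus_\alpha\O(j-|\alpha|)$.

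Let $C^\circ$ and $C_k^\circ$ be the complements of the points $q_i$ in $C$ and $C_k$. The map $\Phi$ is \'etale along $C^\circ$. Thus $C_k^\circ$ and $C^\circ\times_{\P^1}\Lambda$ are both \'etale over $\Lambda$ and have the same reduction. It follows that there is a unique isomorphism between them, over $\Lambda$, that is the identity on $C^\circ$. Under this isomorphism the sections of $L^j$ on $C_k^\circ$ are the expressions $s_0^jf$ in which $f$ satisfies (i) and (ii) of Definition~\ref{Rj}.

It remains to decide when such a section extends over $q_i$. By the Morse lemma with parameters, $X$ has formal coordinates $(u,y_2,\dots,y_n)$ at $q_i$ in which
$$
x=\beta_i+\tilde\delta_i(y)+u^2,\qquad \tilde\delta_i(0)=0 .
$$
We choose the sign of $u$ so that it restricts to $w_i$ on $C$. Let $\delta_i\in\m$ be the class of $\tilde\delta_i$, and set $t=(C,x,\delta_1,\dots,\delta_b)$. The completed local ring of $C_k$ at $q_i$ is $A[[u]]$. On the punctured formal disk, the isomorphism above is an $A$-algebra map $A((u))\to A((w_i))$ that preserves $x$ and reduces to $u\mapsto w_i$. It is therefore given by \eqref{Odelta}. Hence the section extends over $q_i$ exactly when (iii) holds there.

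We have shown that $H^0(C_k,L^j)=s_0^j\,R_j(t)$. Now apply Proposition~\ref{restrict}(a).
\end{proof}

\section{The jump loci}\label{s5}

For a sequence $r=(r_1,\dots,r_{k-1})$ of positive integers, set
$$
T(r)=\big\{\,t\in T\ \big|\ \dim R_j(t)\ge r_j\ \text{ for }1\le j<k\,\big\}.
$$
We will show that $T(r)$ is closed and count its components. This is where the compactification of Section~\ref{s2} is used.

Take $m=2\kappa+k$ in the definition of $\E$, so that $a=m(b-1)\ge\kappa b+k$. Set
\begin{equation}\label{constants}
e=a+2\kappa b^2,\qquad \rho=\mathrm{rank}\,(\E\otimes A)\le k^{n-1}(aN+1).
\end{equation}
Compactify $\m^{\oplus b}$ to $\P^J$. On $Y\times\P^J$, let $\Theta$ be the sum of $B$ and the hyperplane class of $\P^J$. This class is nef.

\begin{lemma}\label{matrix}
For $1\le j<k$ there is a homomorphism
$$
\lambda_j:\ \E\otimes A\ \longrightarrow\ \O(e\Theta)^{\oplus M_j}
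$$
on $Y\times\P^J$, for some $M_j$, whose kernel at each point of $H'\times\m^{\oplus b}$ lying over $t\in T$ is $\Pi^\kappa R_j(t)$.
\end{lemma}

\begin{proof}
If $f\in R_j(t)$, then $f$ has a pole of order at most $2\kappa$ at each $q_i$. Hence $F=\Pi^\kappa f$ lies in $H^0(C,\O(aP))\otimes A$, which is the fiber of $\E\otimes A$ by \eqref{fiberE}. Conversely, an element $F=\sum F_\alpha y^\alpha$ of this fiber belongs to $\Pi^\kappa R_j(t)$ if and only if the following hold.
\begin{enumerate}[(1)]
\item At each unramified point over each $\beta_i$, the Taylor coefficients of $F_\alpha$ in $x-\beta_i$ of order less than $\kappa$ vanish.
\item At each point of $P$, the coefficient of $x^l$ in the Laurent expansion of $F_\alpha$ vanishes for $\kappa b+j-|\alpha|<l\le a$. All of these exponents $l$ are positive.
\item At each $q_i$, we have $w_i^{-2\kappa}F\in\O_{\delta_i}$.
\end{enumerate}
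In (3) we have used that $\Pi/w_i^2$ is a unit of $\cx[[w_i^2]]$. By \eqref{member}, condition (3) is the vanishing of finitely many linear combinations of the Taylor coefficients of the $F_\alpha$ in $w_i$ of order less than $4\kappa$. The coefficients of these combinations are polynomials of degree at most $\kappa$ in the coordinates of $\delta_i$.

The decoration makes each Taylor or Laurent coefficient that occurs here a regular homomorphism $\E\to\O$ over $H'$. We claim that, after multiplication by $\Delta^{2\kappa}$, each one extends to a homomorphism $\E\to B^e$ over $Y$. Since $Y$ is normal, it is enough to show that on any local section of $\E$ its value is locally $O(\|\beta\|^e)$.

Let $\varepsilon=\frac12\min_{i\ne i'}|\beta_i-\beta_{i'}|\le\frac12$. The preimage of the disk $|x-\beta_i|\le\varepsilon$ consists of $N-2$ unramified disks and the disk $|w_i|\le\varepsilon^{1/2}$. By Lemma~\ref{growth}, $|F|=O(\|\beta\|^a)$ on these disks. Cauchy's estimates then bound the Taylor coefficients in (1) and (3) by $O(\|\beta\|^a\varepsilon^{-2\kappa})$. Since $|\Delta|\le2\varepsilon\,(2\|\beta\|)^{b^2}$, their products with $\Delta^{2\kappa}$ are $O(\|\beta\|^e)$. The cover is unramified over $|x|>\|\beta\|$, and Cauchy's estimates on the circle $|x|=2\|\beta\|$ bound the coefficients in (2) by $O(\|\beta\|^a)$. Their products with $\Delta^{2\kappa}$ are again $O(\|\beta\|^e)$, and the claim follows.

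Polynomials of degree at most $\kappa\le e$ on $\m^{\oplus b}$ are sections of $\O(e)$ on $\P^J$. Thus each linear condition above, multiplied by $\Delta^{2\kappa}$, is a homomorphism $\E\otimes A\to\O(e\Theta)$. Let $\lambda_j$ have these as its components. Because $\Delta$ does not vanish on $H'$, the kernel is as stated.
\end{proof}

\begin{prop}\label{count}
The set $T(r)$ is closed in $T$, is empty unless all $r_j\le\rho$, and has at most
$$
(2\rho e)^{b+J}N^{2b}
$$
irreducible components.
\end{prop}

\begin{proof}
By Lemma~\ref{matrix}, $\dim R_j(t)\le\rho$, so assume that all $r_j\le\rho$. Put $p_j=\rho-r_j+1$. Let $\mathcal I$ be the ideal sheaf on $Y\times\P^J$ generated by the minors of size $p_j$ of $\lambda_j$, for all $j$. Its zero set meets $H'\times\m^{\oplus b}$ in the preimage of $T(r)$. In particular $T(r)$ is closed.

The sheaf $\mathcal I\otimes\O(\rho e\Theta)$ is a quotient of a direct sum of bundles of the form
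$$
\textstyle\bigwedge^{p_j}(\E\otimes A)\otimes\O\big((\rho-p_j)e\Theta\big).
$$
These are nef, because $\E$ and $\Theta$ are nef and $p_j\le\rho$. Apply Lemma~\ref{bezout} to each connected component of $Y\times\P^J$ and add the results. This gives
\begin{equation}\label{total}
\sum_W\ \Theta^{\dim W}\cdot W\ \le\ (\rho e)^{b+J}\,\Theta^{b-2+J}\ \le\ (2\rho e)^{b+J}\,d'\,N^{2b},
\end{equation}
where $W$ runs over the irreducible components of the zero set of $\mathcal I$ that meet $H'\times\m^{\oplus b}$. The second inequality follows from \eqref{degH} and the formula $\Theta^{b-2+J}=\binom{b-2+J}{J}\deg(H'/U)$.

Now let $Z$ be an irreducible component of $T(r)$. Its preimage in $H'\times\m^{\oplus b}$ is an \'etale cover of $Z$ of degree $d'$, and its closure is a union of some of the $W$. The map $Z\to\P^{b-2}\times\P^J$ has finite fibers, and $\Theta$ is pulled back from a very ample class on this product. Hence the components lying over $Z$ contribute at least $d'$ to the left side of \eqref{total}. Dividing by $d'$ gives the proposition.
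\end{proof}

\section{Recovering the varieties}\label{s6}

We do not need to know which points of $T(r)$ come from varieties. It is enough that the varieties arising on one component belong to one family.

\begin{prop}\label{recover}
For each irreducible component $Z$ of $T(r)$ there is a flat projective family $\mathcal X\to W^\circ$, where $W^\circ$ is empty or irreducible of dimension at most $b+J$, with the following property. If a stabilizing system on $(X,L)$ determines a point of $Z$, and $h^0(X,L^j)=r_j$ for $1\le j<k$, then $X$ is a fiber of $\mathcal X$.
\end{prop}

\begin{proof}
Let $W$ be an irreducible component of the preimage of $Z$ in $H'\times\m^{\oplus b}$, with its reduced structure. It maps onto $Z$. Let $W_1\subset W$ be the open set where $\dim R_j=r_j$ for all $1\le j<k$. On $W_1$ the maps $\lambda_j$ have constant rank. Since $W_1$ is reduced, the spaces $R_j(t)$ form vector bundles $\mathcal R_j$ there, and multiplication of functions defines homomorphisms
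\begin{equation}\label{mult}
\Sym^j\,\mathcal R_1\longrightarrow\mathcal R_j,\qquad 1\le j<k .
\end{equation}
Let $W_2\subset W_1$ be the open set where they are all surjective. Over $W_2$, let $\mathcal K\subset\Sym\,\mathcal R_1$ be the homogeneous ideal generated by the kernels of \eqref{mult}. In each degree $j<k$ it equals that kernel, so $(\Sym\,\mathcal R_1/\mathcal K)_j=\mathcal R_j$ is locally free. Set $\mathcal X=\mathrm{Proj}(\Sym\,\mathcal R_1/\mathcal K)$, and let $W^\circ\subset W_2$ be the open set over which $\mathcal X$ is flat.

Suppose that $(X,L)$ is as in the statement, and lift its point of $Z$ to $t'\in W$. Proposition~\ref{model} and Definition~\ref{positive}(i) show that $t'\in W_2$, and that at $t'$ the maps \eqref{mult} are the multiplication maps of $(X,L)$. By Proposition~\ref{restrict}(b), the ideal $\mathcal K$ specializes at $t'$ to the ideal $I$ of $X$, and the relations of $I$ are generated in degrees less than $k$. Lemma~\ref{flat} then shows that $\mathcal X$ is flat over $t'$. Thus $t'\in W^\circ$, and the fiber there is $X$.
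\end{proof}

\begin{proof}[Proof of Theorem~\ref{families}]
By Lemma~\ref{exist} and \eqref{bbound}, an $n$-fold of size at most $v$ has a stabilizing system with $N\le\mu^nv$ and $b\le(n+2)N$. By Proposition~\ref{model}, the resulting point lies in $T(r)$ with $r_j=h^0(X,L^j)$. So $X$ is a fiber of one of the families of Proposition~\ref{recover}.

It remains to count these families. With implied constants depending only on $n$, we have
$$
b+J=O(v),\qquad e=O(v^2),\qquad \rho=O(v^2)
$$
by \eqref{constants}. There are $O(v^2)$ choices of $(N,b)$, and for each at most $\rho^{k-1}$ choices of $r$. For each choice, Proposition~\ref{count} gives at most $(2\rho e)^{b+J}N^{2b}=v^{O(v)}$ components.
\end{proof}

\begin{cor}\label{upper}
$\iota_n(v)\le v^{cv}$ for all $v\ge2$.
\end{cor}

\begin{proof}
In a flat projective family, the fibers that define points of $\M_n(v)$ lie over an open subset of the base. (For $n=2$, recall that small deformations of Du Val singularities are Du Val or smooth.) By Theorem~\ref{families}, $\M_n(v)$ is therefore covered by the images of at most $v^{cv}$ irreducible varieties. Each irreducible component of $\M_n(v)$ is the closure of one of these images.
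\end{proof}

\section{The lower bound}\label{s7}

Finally, we show that the bound of Corollary~\ref{upper} has the correct order. As in \cite{BGLM}, the examples are finite covers of a single manifold whose fundamental group maps onto a free group. To tell them apart we use Gromov's count of Lipschitz maps \cite{Gro}.

\begin{prop}\label{lower}
For each $n\ge2$ there is $c_1>0$ such that, for all large $v$, the smooth projective $n$-folds with $K_X$ ample and $K_X^n\le v$ have at least $v^{c_1v}$ pairwise non-isomorphic fundamental groups.
\end{prop}

\begin{proof}
Hirzebruch \cite{Hi} showed that adjoining the fifth roots of the ratios of the six lines of the complete quadrangle gives the function field of a smooth compact quotient $S_0$ of the complex $2$-ball. Three concurrent lines of the quadrangle satisfy a linear relation, so $S_0$ maps onto the Fermat quintic curve. By Stein factorization, $\Gamma=\pi_1(S_0)$ maps onto the fundamental group of a curve of genus at least two, and hence onto the free group on two generators.

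The free group has at least $(d-1)!\,d!$ transitive actions on $\{1,\dots,d\}$, since the first generator may act by any $d$-cycle. Each subgroup of index $d$ is the stabilizer of $1$ for exactly $(d-1)!$ such actions. Therefore $\Gamma$ has at least $d!$ subgroups of index $d$.

Fix one such subgroup $\Gamma'$, and let $S'\to S_0$ be the corresponding cover, with the locally symmetric metric. Let $\varepsilon$ be one tenth of the injectivity radius of $S_0$. A maximal $\varepsilon$-separated subset of $S'$ has at most $a_1d$ points, and $S_0$ is covered by $a_2$ sets of diameter at most $\varepsilon$, where $a_1$ and $a_2$ depend only on $S_0$. Suppose that two $1$-Lipschitz maps $S'\to S_0$ send each point of this subset into a common member of the cover. Then they are everywhere within $3\varepsilon$ of each other, and so are homotopic. Hence there are at most $a_2^{a_1d}$ homotopy classes of $1$-Lipschitz maps $S'\to S_0$.

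If a subgroup $\Gamma''$ of index $d$ is isomorphic to $\Gamma'$, then by Mostow's rigidity theorem \cite{Mo} the corresponding cover is isometric to $S'$. This gives a local isometry $S'\to S_0$, whose homotopy class determines the conjugacy class of $\Gamma''$. That conjugacy class has at most $d$ members. We conclude that the subgroups of index $d$ fall into at least
\begin{equation}\label{groups}
\frac{d!}{d\,a_2^{a_1d}}
\end{equation}
isomorphism classes.

Now let $X_0\subset S_0\times\P^{n-1}$ be a smooth divisor in a sufficiently high multiple of an ample class. Then $K_{X_0}$ is ample by adjunction, and $\pi_1(X_0)=\Gamma$ by the Lefschetz theorem. A subgroup $\Gamma'$ of index $d$ defines an \'etale cover $X\to X_0$ with $K_X$ ample, $K_X^n=d\,K_{X_0}^n$ and $\pi_1(X)=\Gamma'$. Taking $d=\lfloor v/K_{X_0}^n\rfloor$ in \eqref{groups} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
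Smooth varieties in the same connected component of $\M_n(v)$ are diffeomorphic; for $n=2$ this uses the simultaneous resolution of Du Val singularities. So Proposition~\ref{lower} gives the lower bound for $\gamma_n(v)$. The inequality $\gamma_n(v)\le\iota_n(v)$ is clear, and the upper bound is Corollary~\ref{upper}.
\end{proof}

\appendix
\section{Two general lemmas}

Both of the following facts are known. We include proofs because we need them in these particular forms.

\subsection{A B\'ezout inequality}

The first is a variant of the degree bound of Ein and Lazarsfeld \cite{EL}. The equations are allowed to be parameterized by a nef bundle, and their number plays no role.

\begin{lemma}\label{bezout}
Let $V$ be an integral proper Deligne--Mumford stack of dimension $p$ with projective coarse space, and let $V^\circ\subset V$ be an open subscheme. Let $M$ be a nef line bundle and $\mathcal I$ an ideal sheaf such that $\mathcal I\otimes M$ is a quotient of a nef vector bundle. Then
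$$
\sum_W\ M^{\dim W}\cdot W\ \le\ M^p,
$$
where $W$ runs over the irreducible components of the zero set of $\mathcal I$ that meet $V^\circ$.
\end{lemma}

\begin{proof}
The statement is trivial if $\mathcal I=0$. Otherwise, blow up $\mathcal I$, let $F$ be the exceptional divisor, and write $M$ also for its pullback. The line bundle $M-F$ is a quotient of the pullback of a nef bundle, so it is nef. Consequently
$$
M^p\ \ge\ M^p-(M-F)^p\ =\ \sum_{i=0}^{p-1}M^i\,(M-F)^{p-1-i}\cdot F,
$$
and each component of $F$ makes a non-negative contribution to each term.

Let $W$ be a component of dimension $i$ as in the statement. On the components of $F$ that map onto $W$, the class $M^{i+1}$ is zero. Their contribution to the $i$-th term is therefore $e_W\,(M^i\cdot W)$, where $e_W\ge1$ is the Samuel multiplicity of $\mathcal I$ at the generic point of $W$ \cite[\S4.3]{Fu}. Different $W$ use different components of $F$, and the inequality follows.
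\end{proof}

\subsection{Flatness from low degrees}

The second is the usual criterion for flatness by lifting relations.

\begin{lemma}\label{flat}
Let $\O$ be a Noetherian local $\cx$-algebra with residue field $\cx$, let $S$ be a standard graded polynomial ring over $\cx$, and put $S_\O=S\otimes\O$. Let $I_\O\subset S_\O$ be a homogeneous ideal generated in degrees less than $k$, with image $I\subset S$. Suppose that $(S_\O/I_\O)_j$ is free over $\O$ for $j<k$, and that the relations among the minimal generators of $I$ are generated in degrees less than $k$. Then $S_\O/I_\O$ is flat over $\O$.
\end{lemma}

\begin{proof}
For $j<k$, the module $(I_\O)_j$ is a direct summand of $(S_\O)_j$, so it is free and reduces to $I_j$. Lift the minimal generators of $I$ to $I_\O$. By Nakayama's lemma the lifts generate $I_\O$ in degrees less than $k$, and hence in all degrees. They define a surjection $G_\O\to I_\O$ from a free graded module.

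In degrees less than $k$ this is a surjection of free $\O$-modules, so every relation of $I$ in those degrees lifts to its kernel. By hypothesis, all relations then lift. This means that $I_\O\otimes_\O\cx\to I$ is an isomorphism, that is, $\mathrm{Tor}_1^\O(S_\O/I_\O,\cx)=0$. Each graded piece of $S_\O/I_\O$ is finitely generated over $\O$, and is therefore free.
\end{proof}

\end{document}
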